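\documentclass{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\sheaf}[1]{\mathscr{#1}}
\newcommand{\fin}[1]{\mathsf{#1}}
\newcommand{\defined}[1]{\underline{#1}}
\newcommand{\Gm}{\alg{G}_{\mathrm m}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\Ap}{\mathcal A}
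\newcommand{\kk}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Wa}{W_{\mathrm a}}
\newcommand{\Into}{\hookrightarrow}
\newcommand{\Onto}{\twoheadrightarrow}

\begin{document}

\title[Parahoric models and the Shimura correspondence]{Parahoric models of covering groups and the local Shimura correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A central extension of a reductive group by $\alg K_2$ induces an extension by $\Gm$ of the special fibre of each Bruhat--Tits model. Brylinski and Deligne asked for this residual extension in terms of their three invariants. We compute it for every parahoric model of every reductive group, over a henselian discretely valued field with perfect residue field. We use the answer to prove a local Shimura correspondence for tame covers of $p$-adic groups, in every depth. If the group is tamely ramified, and $p$ is odd and prime to the order of the Weyl group, then every genuine Bernstein block is equivalent to a block of depth zero, and its Hecke algebra is a twisted crossed product of a unipotent Hecke algebra of an explicit linear group. For blocks of depth zero, no hypothesis on the group or on $p$ is needed.
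\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Motivation}
Let $\alg G$ be a connected reductive group over a nonarchimedean local field $F$ of residue characteristic $p$. A central extension $\alg K_2\Into\alg G'\Onto\alg G$ gives covers $\tilde G$ of $G=\alg G(F)$ \cite{BD}. We consider the tame ones, whose degree is prime to $p$. One expects the genuine representations of $\tilde G$ to be governed by linear groups.

Savin \cite{Sa88,Sa04} made this precise for Iwahori-spherical representations of covers of split groups, by comparing Hecke algebras. His local Shimura correspondence has been developed for principal series of split groups in \cite{McN,GG,GGK,Wang}. Outside the principal series, there are results for classical groups \cite{HeWu} and general linear groups \cite{Zou}, and on supercuspidal representations of depth zero \cite{HoWe,LZ}.

A general Bernstein block leads away from split groups and hyperspecial subgroups. Even when $\alg G$ is split, Yu's construction \cite{Yu} passes through twisted Levi subgroups, which may be ramified, and through arbitrary parahoric subgroups of these. Over a parahoric subgroup, the cover is controlled by the \emph{residual extension} of \cite[\S12.11]{BD}, a central extension of the special fibre by $\Gm$. Question 12.13(i) of \cite{BD} asks for its computation from the invariants $(Q,\sheaf D,f)$ which classify $\alg G'$. Weissman worked out examples in \cite{We11}. In \cite{We16} he answered the question for hyperspecial models, and deduced a classification of integral models of $\alg G'$ in that case.

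\subsection*{Main results}
First let $F$ be any henselian discretely valued field with perfect residue field, and $\breve F$ its maximal unramified extension. Let $\alg S$ be a maximal $\breve F$-split torus of $\alg G$, with cocharacter lattice $Y_S$. Pushing out $\sheaf D[\breve F]$ by the valuation gives an extension $\ZZ c\Into Y'\Onto Y_S$. To each point $x$ of the apartment we attach a linear lifting $\lambda_x$ of the span of the coroots to $Y'\otimes\RR$. Proposition \ref{Explicit} gives a closed formula for $\lambda_x$ in terms of $Q$ and $f$. For an affine root $\psi$ with gradient $a$, the element
$$\psi^\vee=\lambda_x(a^\vee)-Q(a^\vee)\,\psi(x)\,c$$
is independent of $x$.

\begin{thmA}
The residual extension of the parahoric model at $x$ comes from a central extension of its reductive quotient. That extension has cocharacter lattice $Y'$, and its coroots are the $\psi^\vee$ with $\psi(x)=0$. These identifications are natural in $\alg G'$ and Galois-equivariant.
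\end{thmA}

This is Theorem \ref{Residual}. It answers the question of Brylinski and Deligne for all parahoric models, with no restriction on the ramification of $\alg G$. Theorem \ref{Models} deduces a classification of parahoric integral models of $\alg G'$ over any Dedekind domain with perfect residue fields.

Now let $F$ be local. Our second result is proved in Section \ref{ShimuraSection}.

\begin{thmB}
Let $\mathfrak s$ be a genuine Bernstein block of a tame cover $\tilde G$. Assume either that $\mathfrak s$ has depth zero, or that $\alg G$ splits over a tame extension and $p$ is odd and prime to the order of the absolute Weyl group.
\begin{enumerate}
\item The block $\mathfrak s$ is equivalent to a depth-zero block of the induced cover $\tilde G^0$ of a twisted Levi subgroup $\alg G^0\subset\alg G$.
\item There is a simply-connected semisimple $F$-group $\alg H$, split over $\breve F$, and a unipotent type $u$ of the linear group $H=\alg H(F)$, such that $\mathfrak s$ is equivalent to the category of modules over
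$$\HH(H,u)\rtimes\CC[\Omega_{\mathfrak s},\mu_{\mathfrak s}].$$
Here $\HH(H,u)$ is the Hecke algebra of the type, $\Omega_{\mathfrak s}$ permutes its simple generators, and $\mu_{\mathfrak s}$ is a $2$-cocycle.
\item The affine Weyl group of $\alg H_{\breve F}$ is generated by the reflections in those affine roots $\psi$ of $\alg G^0_{\breve F}$ for which $\psi^\vee$ is orthogonal to the Deligne--Lusztig parameter of the depth-zero block.
\end{enumerate}
\end{thmB}

In particular, the Hecke parameters of $\mathfrak s$ are those of a unipotent block of a linear group. This is the analogue for tame covers of a conjecture of Lusztig \cite{Lu20}. Example \ref{Dual} relates $\alg H$ to the dual group of the cover. We do not compute $\mu_{\mathfrak s}$, and we do not treat covers of degree divisible by $p$, or models with disconnected special fibre.

For linear groups, Theorem B is due to Morris \cite{Mor}, Kim and Yu \cite{KY}, Fintzen \cite{Fin}, Adler, Fintzen, Mishra and Ohara \cite{AFMO1,AFMO2}, and Ohara \cite{Oh}. See also the recent preprints \cite{Types,YuYu} on types for linear groups, which we do not use. Section \ref{LinearSection} follows Ohara's construction, with Theorem A supplying the affine coroots. Section \ref{HeckeSection} follows the strategy of \cite{HL80,Mor,AFMO1}. Section \ref{ExhaustionSection} transfers Fintzen's exhaustion theorem from $G$ to $\tilde G$, by restricting genuine characters to topologically unipotent elements. It uses a discrete form of the gradient argument of He and Nie \cite{HN}. The shape of $\psi^\vee$ is familiar from affine Kac--Moody algebras.

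\section*{Preliminaries}

\subsection*{Brylinski--Deligne invariants}
Reductive groups are connected. Let $\alg K_2\Into\alg G'\Onto\alg G$ be a central extension of Zariski sheaves over a field. Let $\alg T\subset\alg G$ be a maximal torus, with cocharacter lattice $Y$. We recall the invariants $(Q,\sheaf D,f)$ from \cite{BD}, in the notation of \cite[\S1]{We16}.

The first is a Weyl- and Galois-invariant quadratic form $Q$ on $Y$, with bilinear form $B(y,z)=Q(y+z)-Q(y)-Q(z)$. Over any field splitting $\alg T$, commutators of lifts are given by
\begin{equation}\label{Comm}
[u^{y},v^{z}]=\{u,v\}^{B(y,z)}.
\end{equation}
The second is an \'etale central extension $\sheaf D$ of $Y$ by $\Gm$. For a splitting field $L$, take the sections of $\alg G'$ over $L[t^{\pm1}]$ which lie above some $t^y$, and push out along
$$H^0(\alg G_{\mathrm m/L},\alg K_2)\to L^\times,\qquad k\cdot\{t,a\}\mapsto a\quad(k\in K_2(L),\ a\in L^\times).$$
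The result is $\sheaf D[L]$. The normalizer of $\alg T$ acts on it by conjugation. The third invariant is the map $f\colon\sheaf D_Q\to\sheaf D$, where $\sheaf D_Q$ comes from the unique extension $\alg G'_Q$ of the simply-connected cover of the derived group with form $Q$.

\subsection*{Parahoric models}
We refer to \cite{BT,Tits,KP} for the following facts. Let $F$ be henselian and discretely valued, with integers $\OO$ and perfect residue field $\kk$. Extend the valuation, normalized by $\val(F^\times)=\ZZ$, to all algebraic extensions.

The group $\alg G$ is quasisplit over $\breve F$. Hence the centralizer $\alg T$ of a maximal $\breve F$-split torus $\alg S$ is a maximal torus. Let $\alg N$ be the normalizer of $\alg S$, and $\Ap$ its apartment over $\breve F$. An element $g\in\alg T(\breve F)$ translates $\Ap$ by the vector $\nu(g)$ with $\langle\chi,\nu(g)\rangle=-\val\chi(g)$ for all characters $\chi$.

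For $x\in\Ap$, write $\GG_x$ for the parahoric group scheme, and $\fin G_x$ for the reductive quotient of its special fibre. The torus $\alg S$ extends to a subtorus of $\GG_x$, whose special fibre $\fin S$ is a maximal torus of $\fin G_x$. The roots of $\fin G_x$ are the gradients $a$ of the affine roots vanishing at $x$, with their usual coroots $a^\vee$. Each reflection of $\fin G_x$ is represented by an element of $\alg N(\breve F)$ in the parahoric subgroup.

If $x$ is in the building over $F$, then $\GG_x$ descends to $\OO$. Every maximal $\kk$-torus of $\fin G_x$ then arises from some $\alg S$ defined over $F$.

\subsection*{Covering groups}
Suppose $F$ is local. Let $\kk^\times\Into\tilde G\Onto G$ be the pushout of $\alg G'(F)$ by the tame symbol. Every tame cover attached to $\alg G'$ is a quotient of $\tilde G$. Fix a character $\epsilon$ of $\kk^\times$, and call a smooth complex representation \defined{genuine} if $\kk^\times$ acts by $\epsilon$. The case $\epsilon=1$ is that of the linear group. Tildes denote preimages in $\tilde G$.

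Every pro-$p$ subgroup of $G$ lifts uniquely to $\tilde G$, and we identify it with its lift. The lifts are compatible with inclusion and conjugation. Taking unions, the same holds for unipotent radicals of parabolic subgroups. Admissibility, cuspidal support and the Bernstein decomposition hold for $\tilde G$; see \cite{Ber,FP}. A block has \defined{depth zero} if it contains a representation with nonzero vectors fixed by some $G_{y,0+}$.

\section{Integral models}\label{ModelSection}

Let $\OO$ be a Dedekind domain with fraction field $F$. For a smooth $\OO$-scheme $X$ of finite type, write $j$ and $i_\pp$ for the inclusions of the generic fibre and of the fibre at a maximal ideal $\pp$. The following sequence appears in \cite[\S12]{BD} and \cite[\S3.2]{We16}. We record that it is unconditional.

\begin{lemma}\label{Gersten}
We have $R^1j_*\alg K_2=0$, and an exact sequence of Zariski sheaves on $X$,
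$$\alg K_2\Into j_*\alg K_2\overset{\partial}{\Onto}\bigoplus_\pp i_{\pp*}\Gm.$$
It is compatible with pullback along all morphisms of smooth $\OO$-schemes, and with unramified extension of $\OO$.
\end{lemma}

As in \cite{We16}, we fix the sign by $\partial\{u,\varpi\}=\bar u$, for a unit $u$ and a uniformizer $\varpi$.

\begin{proof}
Work on stalks. There is nothing to prove at points of the generic fibre. Let $R$ be the local ring at a point above $\pp$, and write $C_m$ for the Gersten complex of weight $m$. There is an exact sequence
$$0\to C_1(R/\varpi)[-1]\to C_2(R)\to C_2(R[1/\varpi])\to0.$$
The ring $R$ is essentially smooth over a discrete valuation ring, so $C_2(R)$ resolves $K_2(R)$ by \cite[Corollary A.2]{Blo}. The complex $C_1(R/\varpi)$ resolves $(R/\varpi)^\times$. The last complex computes the cohomology of $\alg K_2$ on $\Spec R[1/\varpi]$, by Quillen's theorem. The long exact sequence gives the first two assertions. It also shows that a section of $j_*\alg K_2$ is locally of the form $k\cdot\{u,\varpi\}$, with $k\in K_2(R)$ and $u\in R^\times$. The compatibilities are clear for such sections.
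\end{proof}

Let $\GG$ be a smooth affine $\OO$-group with generic fibre $\alg G$. A central extension is a multiplicative torsor, and so involves only the powers of the group. By the lemma, $\alg G'$ is the same as a central extension of $\GG$ by $j_*\alg K_2$. Pushing out by $\partial$ gives, for each $\pp$, the \defined{residual extension} of the fibre of $\GG$ at $\pp$ by $\Gm$.

Given a morphism $X\to\GG$ with $X$ smooth, a lift $d$ of its generic fibre to $\alg G'$ gives a lift $\partial d$ of its special fibre to the residual extension. The map $d\mapsto\partial d$ is multiplicative.

By quasicompactness, the extension of $\GG$ by $\bigoplus i_{\pp*}\Gm$ comes from a finite partial sum, uniquely after enlarging that sum. Thus the residual extensions have distinguished splittings, well defined for almost all $\pp$. An \defined{integral model} of $\alg G'$ on $\GG$ is a central extension of $\GG$ by $\alg K_2$, together with an identification of its generic fibre with $\alg G'$.

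\begin{proposition}\label{Splittings}
Integral models of $\alg G'$ on $\GG$ have no nontrivial automorphisms. Their isomorphism classes correspond to the families of splittings of the residual extensions which are distinguished for almost all $\pp$.
\end{proposition}

\begin{proof}
By Lemma \ref{Gersten}, reducing a multiplicative $j_*\alg K_2$-torsor to $\alg K_2$ is the same as trivializing its pushout by $\partial$.
\end{proof}

\section{The residual extension}\label{ResidualSection}

Here $F$ is henselian with perfect residue field, and $\alg S\subset\alg T\subset\alg N$ are as in the preliminaries. Take the invariants of $\alg G'$ with respect to $\alg T$. By Hilbert's Theorem 90, $\sheaf D[\breve F]$ is an extension of $Y_S$ by $\breve F^\times$. It is also the second invariant of the restriction of $\alg G'$ to $\alg S$. Its pushout by the valuation is denoted
$$\ZZ c\Into Y'\Onto Y_S.$$
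The group $Y'$ is abelian, since commutators in $\sheaf D$ are signs. The group $\alg N(\breve F)$ acts on $Y'$, fixing $c$.

\subsection{Lifting coroots}
Let $\mathfrak a\subset Y_S\otimes\RR$ be the span of the coroots. Invariance of $Q$ under the reflection in a root $a$ gives
\begin{equation}\label{Reflection}
B(v,a^\vee)=Q(a^\vee)\,a(v).
\end{equation}
In particular, central vectors are orthogonal to $\mathfrak a$. We may therefore use the reduced apartment in this section.

\begin{lemma}\label{Lift}
There is a unique family of linear sections $\lambda_x\colon\mathfrak a\to Y'\otimes\RR$, for $x\in\Ap$, such that
$$\lambda_{x+v}(y)=\lambda_x(y)+B(v,y)\,c,\qquad g\cdot\lambda_x(y)=\lambda_{gx}(gy)\quad(g\in\alg N(\breve F)).$$
\end{lemma}

\begin{proof}
Let $g\in\alg T(\breve F)$, and write $g=\prod u_i^{y_i}$ over a splitting field. By \eqref{Comm}, conjugation by $g$ multiplies a lift of $t^y$ by $\prod\{t,u_i\}^{-B(y_i,y)}$. As $\nu(g)=-\sum\val(u_i)y_i$, we obtain
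\begin{equation}\label{TorusAction}
g\cdot y'=y'+B(\nu(g),y)\,c\qquad\text{for }y'\in Y'\text{ above }y.
\end{equation}
Let $x_0\in\Ap$ be special. By \eqref{TorusAction}, its stabilizer in $\alg N(\breve F)$ acts on the affine space of sections through the finite Weyl group. This group fixes no nonzero linear form on $\mathfrak a$, so it fixes exactly one section. That section must be $\lambda_{x_0}$, and the first formula then defines every $\lambda_x$.

The second formula holds for the stabilizer of $x_0$, by invariance of $B$. It holds for $\alg T(\breve F)$ by \eqref{TorusAction}. These two subgroups generate $\alg N(\breve F)$.
\end{proof}

To compute $\lambda_x$, choose a finite Galois extension $L/\breve F$ splitting $\alg T$, and a pinning $(e_\alpha)$ over $L$. Let $e_{-\alpha}$ be the opposite root homomorphisms. The extension $\alg G'_Q$ splits uniquely over root subgroups \cite[\S11]{BD}. Using these splittings, define for each simple root $\alpha$
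$$w_\alpha(t)=e_\alpha(t)e_{-\alpha}(-t^{-1})e_\alpha(t),\qquad h_\alpha(t)=w_\alpha(t)w_\alpha(-1).$$
Let $d_\alpha\in\sheaf D_Q[L]$ be the class of $h_\alpha(t)$. It lies above $\alpha^\vee$ and depends only on $Q$ and the pinning.

Let $x_e$ be the point of the apartment $\Ap_L$ of $\alg T_L$ fixed by all the $w_\alpha(1)$. Recall that $\Ap$ embeds $\alg N(\breve F)$-equivariantly in $\Ap_L$. We view $Y'\otimes\RR$ inside the pushout of $\sheaf D[L]$ by $\val$, tensored with $\RR$.

\begin{proposition}\label{Explicit}
For $x\in\Ap$ and $y=\sum_\alpha m_\alpha\alpha^\vee\in\mathfrak a$,
$$\lambda_x(y)=\sum_\alpha m_\alpha\val f(d_\alpha)+B(x-x_e,y)\,c.$$
\end{proposition}

\begin{proof}
Lemma \ref{Lift} applies over $L$. By uniqueness, the family over $L$ restricts to the family over $\breve F$. So it suffices to prove $\lambda_{x_e}(\alpha^\vee)=\val f(d_\alpha)$ over $L$.

We have $w_\alpha(-t)=w_\alpha(t)^{-1}$. We also have $h_\alpha(u)h_\alpha(v)=\{u,v\}^{Q(\alpha^\vee)}h_\alpha(uv)$, which holds for any pointed section above $\alpha^\vee$ by \cite[\S3]{BD}. Hence
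$$w_\alpha(1)^{-1}h_\alpha(t)w_\alpha(1)=\bigl(h_\alpha(-t)h_\alpha(-1)^{-1}\bigr)^{-1}=\{t,-1\}^{Q(\alpha^\vee)}h_\alpha(t)^{-1}.$$
Thus $w_\alpha(1)$ negates $\val f(d_\alpha)$. It fixes $x_e$, so it also negates $\lambda_{x_e}(\alpha^\vee)$. The difference of these two elements is a multiple of $c$, which is fixed. The difference is therefore zero.
\end{proof}

For an affine root $\psi$ over $\breve F$ with gradient $a$, define the \defined{affine coroot}
\begin{equation}\label{Coroot}
\psi^\vee=\lambda_x(a^\vee)-Q(a^\vee)\,\psi(x)\,c.
\end{equation}
It is independent of $x$, by \eqref{Reflection}.

\subsection{The root datum}

\begin{thm}\label{Residual}
Let $x\in\Ap$. The residual extension of $\GG_x$ is the pullback of a canonical central extension $\Gm\Into\fin G'_x\Onto\fin G_x$. Let $\fin S'$ be the preimage of $\fin S$. There is a canonical isomorphism of extensions $Y'\cong X_*(\fin S')$, under which the coroots of $\fin G'_x$ are the $\psi^\vee$ with $\psi(x)=0$. It is natural in $\alg G'$, and is $\Gal(\breve F/F)$-equivariant when $\alg S$ and $x$ are defined over $F$.
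\end{thm}

In particular every $\psi^\vee$ lies in $Y'$. By \cite[Theorem 1.1]{We11}, the Galois module $Y'$ with its lifted coroots determines $\fin G'_x$ over $\kk$, up to unique isomorphism.

\begin{proof}
The preimage of the unipotent radical of the special fibre is connected and nilpotent. As $\kk$ is perfect, it is the product of $\Gm$ with its unipotent radical. Dividing by the latter gives $\fin G'_x$.

Let $d\in\alg G'(\breve F[t^{\pm1}])$ lie above $t^y$, with $y\in Y_S$. The cocharacter $y$ extends over the integers of $\breve F$. So $\partial d$ is a morphism of varieties from $\Gm$ to the torus $\fin S'$, lifting $y$. Such a morphism is uniquely a constant times a cocharacter, and we send $d$ to that cocharacter.

This is a homomorphism, and it sends $k\cdot\{t,a\}$ to $\val(a)$ times the central cocharacter. It therefore induces a morphism $Y'\to X_*(\fin S')$ of extensions of $Y_S$ by $\ZZ$, necessarily an isomorphism. The construction involves only the integral torus extending $\alg S$. It is natural in $\alg G'$, commutes with the Galois action, and commutes with conjugation by elements of $\alg N(\breve F)$ in the parahoric subgroup.

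Suppose $\psi(x)=0$, and let $a$ be the gradient of $\psi$. Choose $g\in\alg N(\breve F)$ in the parahoric subgroup, representing the reflection in $a$. The coroot of $\fin G'_x$ attached to $a$ lies above $a^\vee$ and is negated by $g$. Since $gx=x$, the same is true of $\psi^\vee=\lambda_x(a^\vee)$. Their difference is a multiple of $c$ which is negated by $g$, so it vanishes.
\end{proof}

\begin{example}
Let $L/F$ be separable and totally ramified of degree $e$, possibly wild. Let $\alg G$ be the restriction of scalars of $\alg{SL}_{2/L}$, with $Q=1$ on absolute coroots. Then $a^\vee$ is a sum of $e$ orthogonal coroots, and $Q(a^\vee)=e$. With a vertex $x_0$ as origin, the affine roots are $\pm a+m/e$ for $m\in\ZZ$. Their coroots are $\pm\lambda_{x_0}(a^\vee)-mc$.
\end{example}

\subsection{Classification of integral models}
Let $\OO$ be a Dedekind domain with perfect residue fields. Let $\GG$ be a smooth affine model of $\alg G$ which is parahoric over every henselization. For each $\pp$, choose a corresponding point $x_\pp$ and a torus $\alg S_\pp$ as above, defined over the henselization. Let $\Lambda_\pp$ be the set of Galois-invariant homomorphisms $\tau\colon Y'_\pp\to\ZZ$ such that
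$$\tau(c)=1,\qquad\tau(\psi^\vee)=0\ \text{ whenever }\psi(x_\pp)=0.$$

\begin{thm}\label{Models}
The set $\Lambda_\pp$ parameterizes the splittings of the residual extension at $\pp$. The integral models of $\alg G'$ on $\GG$ are classified, up to unique isomorphism, by the restricted product of the $\Lambda_\pp$ with respect to the distinguished splittings.
\end{thm}

\begin{proof}
A splitting is the same as a character of the residual extension which is the identity on $\Gm$. Characters factor through $\fin G'_{x_\pp}$, and correspond to Galois-invariant characters of $\fin S'$ orthogonal to all coroots. Apply Theorem \ref{Residual} and Proposition \ref{Splittings}.
\end{proof}

\section{The linear group}\label{LinearSection}

From now on $F$ is local, and buildings are enlarged and carry invariant metrics. Taking $X=\Spec\OO$ in Section \ref{ModelSection} gives
$$\tilde G_{h,0}/G_{h,0+}=\fin G'_h(\kk)$$
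for every point $h$ of the building $\mathcal B(G)$.

Let $A$ be the affine span of a facet in an apartment of $\mathcal B(G)$. Its walls are the zero sets of affine roots which are nonconstant on $A$. Let $\fin L$ be the reductive quotient attached to the facet. For each $h\in A$, the group $\fin L$ is a Levi subgroup of $\fin G_h$, through the parahoric model of the Levi subgroup of $\alg G$ defined by $A$. By functoriality, its preimage $\fin L'\subset\fin G'_h$ is independent of $h$.

Let $\sigma$ be an irreducible genuine cuspidal representation of $\fin L'(\kk)$. Suppose $h$ lies on at most one wall of $A$. Then $\fin L'$ is either $\fin G'_h$ or a maximal proper Levi subgroup, so the Harish-Chandra induction of $\sigma$ to $\fin G'_h(\kk)$ has length at most two. Let $q_h(\sigma)\geq1$ be the ratio of the dimensions of the two constituents, or $1$ if there is only one.

\subsection{Finite groups}
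Choose a maximal $\kk$-torus $\fin S'\subset\fin L'$ and a character $\theta$ of $\fin S'(\kk)$ such that $\sigma$ occurs in the Deligne--Lusztig character $R_{\fin S'}^{\fin L'}(\theta)$. Let $\kk'$ be a finite field splitting $\fin S'$, and let $\zeta$ generate $\kk'^\times$. Define a character of $X_*(\fin S')$ by
$$\vartheta(y')=\theta\bigl(N_{\kk'/\kk}\,y'(\zeta)\bigr).$$
Its kernel is Frobenius-stable, and consists of the cocharacters called \defined{orthogonal} to $\theta$. The order of $\vartheta(c)$ is the order $n$ of $\epsilon$.

Let $\fin L_\theta\subset\fin G_{h,\theta}$ be the reductive $\kk$-groups with maximal torus $\fin S'$ whose coroots are those coroots of $\fin L'$, respectively $\fin G'_h$, which are orthogonal to $\theta$. We use the following consequences of Lusztig's Jordan decomposition \cite{Lu84}.

\begin{proposition}\label{Finite}
\begin{enumerate}
\item The group $\fin L_\theta(\kk)$ has a cuspidal unipotent representation $u$. The connected centres of $\fin L_\theta$ and $\fin L'$ have the same split rank.
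\item The number $q_h(\sigma)$ equals the corresponding ratio for the induction of $u$ to $\fin G_{h,\theta}(\kk)$.
\item This ratio exceeds $1$ if $\fin G_{h,\theta}\neq\fin L_\theta$. The ratio, and the existence of $u$, depend only on the Weyl groups of $\fin L_\theta\subset\fin G_{h,\theta}$ with their Frobenius actions.
\end{enumerate}
\end{proposition}

See \cite[Theorem 3.2.22]{GM} for (1), \cite[\S3.2]{Oh} for (2), and \cite[\S3 and Table II]{Lu78} for (3).

\subsection{Integral affine roots}
Lift the image of $\fin S'$ in $\fin L$ to a maximal $\breve F$-split $F$-torus $\alg S$, whose apartment $\Ap$ over $\breve F$ contains $A$. Theorem \ref{Residual} identifies $X_*(\fin S')$ with $Y'$, simultaneously for all $h\in A$. Put
$$\Psi_\theta=\{\psi:\vartheta(\psi^\vee)=1\},$$
and let $W_\theta$ be the group generated by the reflections $r_\psi$ with $\psi\in\Psi_\theta$.

\begin{proposition}\label{LinearGroup}
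There is a simply-connected semisimple $F$-group $\alg H$, split over $\breve F$ and with affine Weyl group $W_\theta$ over $\breve F$, with the following property. There is a facet of $\mathcal B(H)$ with affine span $A_H$, a cuspidal unipotent representation $u$ of its reductive quotient, and an orthogonal projection $A\Onto A_H$, $h\mapsto\bar h$, such that:
\begin{enumerate}
\item walls of $A_H$ pull back to walls of $A$;
\item if $h$ lies on at most one wall of $A$, then $q_h(\sigma)=q_{\bar h}(u)$, and this number exceeds $1$ exactly when $\bar h$ lies on a wall of $A_H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi,\psi_1$ have gradients $a,b$. Evaluating \eqref{Coroot} at a zero of $\psi$ gives
$$(r_\psi\psi_1)^\vee=\psi_1^\vee-\langle a,b^\vee\rangle\psi^\vee,\qquad(\psi+n)^\vee=\psi^\vee-nQ(a^\vee)c.$$
So $\Psi_\theta$ is stable under $W_\theta$ and under $\psi\mapsto\psi\pm n$. It is also stable under the Frobenius $\varphi$. Hence there is a $\varphi$-stable orthogonal decomposition $\Ap=\Ap_\theta\times\Ap_1$, where $W_\theta$ acts trivially on $\Ap_1$ and as a product of irreducible affine Weyl groups on $\Ap_\theta$ \cite[Ch.~V, \S3; Ch.~VI, \S2]{Bou}.

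Take $x$ in the original facet. Choose $w$ in the stabilizer of $x$ in $W_\theta$ such that $w\varphi$ preserves a $W_\theta$-alcove whose closure contains $x$. Then $w\varphi$ is an automorphism of the affine Coxeter diagram. By \cite[\S4]{Tits}, every such automorphism is the Frobenius of a simply-connected $F$-group split over $\breve F$. This defines $\alg H$, and identifies an apartment of $\alg H_{\breve F}$, with its Frobenius, with $(\Ap_\theta,w\varphi)$.

Let $A_H$ be the set of $w\varphi$-fixed points of $\Ap_\theta$ lying on every wall through the image $\bar x$ of $x$. It is the affine span of the facet of $\bar x$ in $\mathcal B(H)$. Since $w$ fixes the intersection of those walls, we may replace $w\varphi$ by $\varphi$ in this description.

Likewise, $A$ is the set of $\varphi$-fixed points of $\Ap$ lying on the zero set of every affine root vanishing at $x$. By Proposition \ref{Finite}(1), it suffices here to use the affine roots in $\Psi_\theta$. Therefore $A=A_H\times\Ap_1^\varphi$, which gives the projection and (1).

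Let $h\in A$. By Theorem \ref{Residual}, the roots of $\fin G_{h,\theta}$ are the gradients of the $\psi\in\Psi_\theta$ vanishing at $h$. So $\fin G_{h,\theta}$ and the reductive quotient of $\alg H$ at $\bar h$ have the same Weyl group. Their Frobenius actions differ by $w$, which lies in the Weyl group of $\fin L_\theta$. Proposition \ref{Finite} now gives $u$ and (2).
\end{proof}

\begin{example}\label{Dual}
Suppose $\alg G$ splits over $\breve F$, and take a hyperspecial point $x_0\in\Ap$ as origin. Put $n_\alpha=n/\gcd(n,Q(\alpha^\vee))$. The affine root $\alpha+m$ is in $\Psi_\theta$ if and only if
$$\vartheta(\lambda_{x_0}(\alpha^\vee))=\vartheta(c)^{mQ(\alpha^\vee)}.$$
A solution $m$ exists if and only if $\vartheta(\lambda_{x_0}(n_\alpha\alpha^\vee))=1$, and the solutions then form a coset of $n_\alpha\ZZ$. So the coroots of $\alg H$ are the $n_\alpha\alpha^\vee$ killed by $\vartheta\circ\lambda_{x_0}$.

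The $n_\alpha\alpha^\vee$ are the roots of the dual group of the $n$-fold cover \cite{McN,We18}. Thus $\vartheta\circ\lambda_{x_0}$ defines a semisimple element of the adjoint dual group, and the root system of its centralizer is dual to that of $\alg H$.
\end{example}

\section{Hecke algebras}\label{HeckeSection}

\subsection{Yu data}
Suppose $\alg G$ splits over a tame extension and $p$ is odd. A \defined{Yu datum} will mean a sequence of tame twisted Levi subgroups $\alg G^0\subset\dots\subset\alg G^d=\alg G$, with generic characters $\phi_i$ of $G^i$ of depths $r_i$, as in \cite{Yu} and \cite[\S4.1]{AFMO2}. We include neither a point nor a depth-zero representation. We also allow the \defined{trivial datum}, $d=0$ and $\phi_0=1$, for arbitrary $\alg G$ and $p$. For $y\in\mathcal B(G^0)\subset\mathcal B(G)$, put
\begin{align*}
K_y&=G^0_{y,0}\,G^1_{y,r_0/2}\cdots G^d_{y,r_{d-1}/2},\\
J_y&=G^0_{y,0+}\,G^1_{y,r_0/2}\cdots G^d_{y,r_{d-1}/2},\\
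K_y^+&=G^0_{y,0+}\,G^1_{y,(r_0/2)+}\cdots G^d_{y,(r_{d-1}/2)+}.
\end{align*}
Yu constructs a character $\chi_y$ of $K_y^+$ and a Heisenberg--Weil representation $\kappa_y$ of $K_y$. We include in $\kappa_y$ the quadratic twist of \cite{FKS}. All of these are equivariant under $G^0$.

Let $A$ be the affine span of a facet in the apartment of a maximal split torus $\alg S_0\subset\alg G^0$. Let $\alg Z\subset\alg S_0$ be the subtorus parallel to $A$, and $\alg M$ its centralizer in $\alg G$. The group $P=M\cap G^0_{y,0}$ is independent of $y\in A$. Let $N_A$ be the group generated by $P$ and the elements of $G^0$ which normalize $\alg S_0$ and preserve $A$. Then $N_A/P$ acts properly on $A$.

From now on, a \defined{wall} of $A$ is a level set $\psi=r_{i-1}/2$, where $\psi$ is an affine root of $G^i$ which is nonconstant on $A$, and $r_{-1}=0$. The walls form a locally finite $N_A$-stable family. A point of $A$ is \defined{generic} if it lies on no wall.

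The following known facts concern only the linear group.

\begin{proposition}\label{YuFacts}
\begin{enumerate}
\item[(a)] The groups $K_y^+\subset J_y$ are normal pro-$p$ subgroups of $K_y$. We have $K_y\cap G^0=G^0_{y,0}$ and $K_y/J_y=\fin G^0_y(\kk)$. The restriction $\kappa_y|_{J_y}$ is $\chi_y$-isotypic, and is the only irreducible representation of $J_y$ containing $\chi_y$.
\item[(b)] Every element of $G$ intertwining $\chi_y$ lies in $K_yG^0K_y$.
\item[(c)] For $g\in G^0$, the space $\Hom_{J_y\cap J_{gy}}(\kappa_y,\kappa_{gy})$ is a line. Its elements commute with $G^0_{y,0}\cap G^0_{gy,0}$.
\item[(d)] If $y$ is close enough to $h$, then $K_h^+\subset K_y^+$, the character $\chi_y$ extends $\chi_h$, and $K_y\subset G^0_{y,0}J_h\subset K_h$. The restriction of $\kappa_h$ to $G^0_{y,0}J_h$ is induced from $\kappa_y$.
\item[(e)] For generic $y\in A$, the group $K_M=K_y\cap M$ and the representation $\kappa_M=\kappa_y|_{K_M}$ are independent of $y$. For opposite parabolic subgroups $MU$ and $M\bar U$,
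$$K_y=(K_y\cap\bar U)\,K_M\,(K_y\cap U).$$
The group $K_y\cap U$ lies in the kernel of $\chi_y$. It is generated by the affine root subgroups of the $G^i$ which lie in $U$ and satisfy $\psi(y)>r_{i-1}/2$.
\item[(f)] The representation $\kappa_M$ extends to $N_AK_M$.
\end{enumerate}
\end{proposition}

For the trivial datum these are standard. In general, (a) and (b) are in \cite[\S\S4, 9, 11]{Yu}. Part (c) is \cite[Proposition 12.3 and the proof of Proposition 4.6]{Yu}, as corrected in \cite[\S4.1]{FKS}. Part (d) is G\'erardin's induction formula \cite[Theorem 2.4]{Ger}, whose sign character is cancelled by \cite[Lemma 4.1.2]{FKS}; see \cite[\S3]{AFMO2}. For (e), see \cite{KY} and \cite[\S4]{AFMO2}. Part (f) is the extension theorem of \cite[\S4]{AFMO2}.

\subsection{Intertwining}
Apply Section \ref{LinearSection} to $\alg G^0$, and fix an irreducible genuine cuspidal representation $\sigma$ of $\fin L'(\kk)$. For generic $y\in A$, define the irreducible representation
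$$\rho_y=\kappa_y\otimes\sigma$$
of $\tilde K_y$. By (e), all the $\rho_y$ can be realized on the space of $\rho_M=\kappa_M\otimes\sigma$.

For a genuine representation $V$ of $\tilde G$, put $V^y=\Hom_{\tilde K_y}(\rho_y,V)$. Maps $V^y\to V^z$ which are natural in $V$ are given by Hecke functions, and their supports are unions of double cosets $K_zgK_y$. Fix a generic point $x$. The Hecke algebra $\HH$ is the algebra of natural endomorphisms of $V^x$.

Let $\Theta_{z,y}\colon V^y\to V^z$ be composition with the projection onto the $\chi_z$-isotypic subspace. Say that $z$ is \defined{between} $y$ and $y'$ if no wall separates $z$ from both. In that case, choose $U$ whose weights under $\alg Z$ are nonnegative on $y'-y$. By (e),
$$K_y\cap U\subset K_z\cap U\subset K_{y'}\cap U,$$
and the reverse inclusions hold for $\bar U$. So $\Theta_{z,y}$ is averaging over $K_z\cap U$. Since $\rho_y$ is trivial on $K_y\cap U$, it is a nonzero operator, supported on $K_zK_y$. Moreover,
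\begin{equation}\label{Transitive}
\Theta_{y',z}\Theta_{z,y}=\Theta_{y',y}\qquad\text{if $z$ is between $y$ and $y'$.}
\end{equation}

The same inclusions give $K_yK_z\subset\bar UK_MU$. If $\bar umu$ normalizes $\alg Z$, then uniqueness of this factorization shows that $u$ and $\bar u$ centralize $\alg Z$, so $u=\bar u=1$. Taking $z=gy$, we obtain
\begin{equation}\label{Cosets}
N_G(\alg Z)\cap K_ygK_y=K_Mg\qquad(g\in N_A).
\end{equation}

Let $W_\rho\subset N_A/P$ be the stabilizer of the isomorphism class of $\rho_M$. For $w\in W_\rho$, choose a representative $\dot w\in\tilde N_A$ and an automorphism $t_w$ of the space of $\rho_M$ with $t_w\rho_M(k)=\rho_M(\dot wk\dot w^{-1})t_w$. Define
$$[w]\colon V^y\xrightarrow{\sim}V^{wy},\qquad\phi\mapsto\dot w\circ\phi\circ t_w^{-1}.$$
Then $[w]\Theta_{z,y}=\Theta_{wz,wy}[w]$, and $[w][w']=\mu(w,w')[ww']$ for a $2$-cocycle $\mu$.

\begin{lemma}\label{Basis}
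For generic $y$, the operators $\Theta_{y,wy}[w]$, $w\in W_\rho$, form a basis of the natural endomorphisms of $V^y$.
\end{lemma}

\begin{proof}
They are nonzero, and are supported on the double cosets $K_y\dot wK_y$, which are distinct by \eqref{Cosets}. Conversely, suppose a lift of $g$ intertwines $\rho_y$. By uniqueness of lifts of pro-$p$ groups, $g$ intertwines $\chi_y$. By (b) and the Bruhat decomposition, we may assume that $g\in G^0$ normalizes $\alg S_0$. By (c), the lift of $g$ intertwines $\sigma$.

The image of $G^0_{y,0}\cap G^0_{gy,0+}$ in $\fin L'(\kk)$ is the unipotent radical of the parabolic subgroup defined by the vector $gy-y$. It has fixed vectors in $\sigma$, so by cuspidality it is trivial. Thus every affine root of $G^0$ vanishing at $y$ vanishes at $gy$. The converse holds by symmetry, so $gA=A$. Restricting an intertwiner to $\tilde K_M$ shows that $g$ represents an element of $W_\rho$, and that the intertwiner is unique up to a scalar.
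\end{proof}

\subsection{Crossing a wall}

\begin{lemma}\label{Wall}
Let $h$ lie on exactly one wall $\Pi$. Let $y,z$ be generic points close to $h$, on opposite sides of $\Pi$.
\begin{enumerate}
\item The operator $\Theta_{z,y}$ is invertible.
\item If $q_h(\sigma)=1$, then $\Theta_{y,z}\Theta_{z,y}$ is a scalar $c_\Pi$.
\item If $q_h(\sigma)>1$, there is an involution $s_\Pi\in W_\rho$, represented in $G^0_{h,0}$, which acts as the reflection in $\Pi$. The operator $\Theta_{y,z}[s_\Pi]$ has a quadratic minimal polynomial, whose roots have ratio $-q_h(\sigma)$.
\end{enumerate}
The number $q_\Pi=q_h(\sigma)$, the scalar $c_\Pi$ and the element $s_\Pi$ depend only on $\Pi$.
\end{lemma}

\begin{proof}
Let $R_y\sigma$ be the representation of $\tilde G^0_{h,0}$ induced from $(\tilde G^0_{y,0},\sigma)$. It is a Harish-Chandra induction. By (d),
$$\Ind_{\tilde K_y}^{\tilde K_h}\rho_y\cong\kappa_h\otimes R_y\sigma,$$
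compatibly with the gradings by $G^0_{h,0}/G^0_{y,0}$. The same holds for $z$. As $\kappa_h|_{J_h}$ is irreducible, Hecke operators supported in $K_h$ correspond to homomorphisms among $R_y\sigma$ and $R_z\sigma$.

Comparing supports, $\Theta_{z,y}$ corresponds to a nonzero multiple of the standard intertwiner between the two inductions. That intertwiner is invertible \cite{HL94}, which proves (1). If $R_y\sigma$ is irreducible, then $\Theta_{y,z}\Theta_{z,y}$ is scalar.

Suppose $R_y\sigma$ is reducible. The group $(N_A\cap G^0_{h,0})/P$ is the relative Weyl group of $\fin L$ in $\fin G^0_h$, and has order at most two. It is determined by the affine roots vanishing at $h$, hence by $\Pi$. By Lemma \ref{Basis}, it has a nontrivial element $s_\Pi$ lying in $W_\rho$. This element acts as the reflection in $\Pi$.

The operator $T=\Theta_{y,z}[s_\Pi]$ is invertible. It has trace zero on $\kappa_h\otimes R_y\sigma$, because its support misses $K_y$. So its eigenvalues on the two constituents have ratio $-q_h(\sigma)$. Since $T^2$ is a nonzero multiple of $\Theta_{y,z}\Theta_{z,y}$, both (2) and (3) follow.

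Finally let $(h',y',z')$ be another choice, with $y'$ on the same side of $\Pi$ as $y$. By \eqref{Transitive},
$$\Theta_{z',y'}\Theta_{y',y}=\Theta_{z',z}\Theta_{z,y},\qquad\Theta_{y',z'}\Theta_{z',z}=\Theta_{y',y}\Theta_{y,z}.$$
All the operators $\Theta$ are invertible, by (1) and \eqref{Transitive}. So $\Theta_{y',z'}\Theta_{z',y'}$ is conjugate to $\Theta_{y,z}\Theta_{z,y}$, and so is $\Theta_{z,y}\Theta_{y,z}$. The eigenvalues of this operator determine $q_\Pi^2$ and $c_\Pi$.
\end{proof}

Call $\Pi$ \defined{relevant} if $q_\Pi>1$. The group $W_\rho$ preserves $q_\Pi$ and $c_\Pi$. So the $s_\Pi$, for relevant $\Pi$, generate a normal subgroup $\Wa\subset W_\rho$.

The group $\Wa$ acts faithfully on $A$. Indeed, a product of elements of parahoric subgroups which fixes $x$ lies in $G^0_{x,0}$, and $N_A\cap G^0_{x,0}=P$. Let $C$ be the chamber of the relevant walls containing $x$, and $\Omega$ its stabilizer in $W_\rho$. By \cite[Ch.~V, \S3]{Bou}, $\Wa$ is a Coxeter group on the reflections in the finitely many walls of $C$, and $W_\rho=\Wa\rtimes\Omega$. The length $\ell(w)$ counts the relevant walls separating $x$ from $wx$.

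\begin{proposition}\label{Presentation}
There is an isomorphism $\HH\cong\HH(\Wa,q)\rtimes\CC[\Omega,\mu]$, where $\HH(\Wa,q)$ is the Iwahori--Hecke algebra of $\Wa$ with parameters $q_\Pi$.
\end{proposition}

\begin{proof}
Fix a square root of every complex number. Let $\Theta^\natural_{z,y}$ be $\Theta_{z,y}$ divided by the product of the $\sqrt{c_\Pi}$, over the irrelevant walls separating $y$ from $z$. We claim that
\begin{equation}\label{Natural}
\Theta^\natural_{y',z}\Theta^\natural_{z,y}=\Theta^\natural_{y',y}\quad\text{if no relevant wall separates $z$ from both $y$ and $y'$.}
\end{equation}
Let $z'$ be obtained from $z$ by crossing one wall $\Pi$ towards $y'$. If $\Pi$ does not separate $z$ from $y$, then $\Theta^\natural_{z',z}\Theta^\natural_{z,y}=\Theta^\natural_{z',y}$ by \eqref{Transitive}. Otherwise $\Pi$ is irrelevant, and the same equality follows from $\Theta^\natural_{z,y}=\Theta^\natural_{z,z'}\Theta^\natural_{z',y}$ and $\Theta^\natural_{z',z}\Theta^\natural_{z,z'}=1$. The hypothesis of \eqref{Natural} still holds for $z'$, so the claim follows by induction.

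Put $T_w=\Theta^\natural_{x,wx}[w]$. By \eqref{Natural}, $T_wT_{w'}=\mu(w,w')T_{ww'}$ whenever the lengths add. Let $s=s_\Pi$ be simple, and take $y\in C$ close to a general point of its face in $\Pi$. By \eqref{Natural}, $T_s$ is conjugate under $\Theta^\natural_{y,x}$ to the operator of Lemma \ref{Wall}(3). Since $q_\Pi\neq1$, exactly one multiple $T'_s$ of $T_s$ has eigenvalues $-1$ and $q_\Pi$.

If $s,s'$ are simple, $sw=ws'$ and $\ell(sw)>\ell(w)$, then $T_w^{-1}T'_sT_w$ is a multiple of $T'_{s'}$ with the same eigenvalues. It therefore equals $T'_{s'}$. Taking for $w$ an alternating product of two simple reflections gives the braid relations. Taking $w\in\Omega$ gives the action of $\Omega$. The resulting homomorphism to $\HH$ is bijective, by Lemma \ref{Basis}.
\end{proof}

\subsection{Bernstein blocks}
Let $\Omega_0\subset\Omega$ be the finite subgroup acting trivially on $A$. It is represented in $M$. The $[w]$ with $w\in\Omega_0$ span a semisimple algebra $\HH_0$, which commutes with $\HH(\Wa,q)$.

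Let $e\in\HH_0$ be a primitive idempotent. Let $\Omega_e\subset\Omega/\Omega_0$ be the stabilizer of the class of the simple module $\HH_0e$. For $w\in\Omega$, the space $e\HH_0T_we$ is a line spanned by a unit of $e\HH e$ if $w$ maps into $\Omega_e$, and is zero otherwise. Thus
\begin{equation}\label{Corner}
e\HH e\cong\HH(\Wa,q)\rtimes\CC[\Omega_e,\mu_e]
\end{equation}
for a $2$-cocycle $\mu_e$.

\begin{proposition}\label{Block}
The irreducible $V$ with $eV^x\neq0$ are those of a single Bernstein block. The functor $V\mapsto eV^x$ is an equivalence from this block to the category of $e\HH e$-modules.
\end{proposition}

\begin{proof}
For a representation $E$ of $\tilde M$, put $E^\rho=\Hom_{\tilde K_M}(\rho_M,E)$. We first show that, for every parabolic subgroup $MU$, the map to the Jacquet module
\begin{equation}\label{Jacquet}
V^x\to(V_U)^\rho
\end{equation}
is bijective. Let a generic $y$ move so that all weights of $U$ tend to $+\infty$ on $y-x$. Then $K_y\cap U$ exhausts $U$, and $K_y\cap\bar U$ shrinks to the identity. The bijection $\Theta_{y,x}$ is averaging over $K_y\cap U$, so it commutes with the maps to $(V_U)^\rho$.

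An element of the kernel of \eqref{Jacquet} is killed by some $\Theta_{y,x}$, and hence is zero. An element of $(V_U)^\rho$ lifts to $\Hom_{\tilde K_M}(\rho_M,V)$, and the lift is fixed by $K_y\cap\bar U$ for distant $y$. Averaging it over $K_y\cap U$ gives a lift in $V^y$. So \eqref{Jacquet} is bijective. It is clearly $\HH_0$-linear.

An element of $\tilde M$ intertwining $\rho_M$ also intertwines $\rho_x$, by (e). By Lemma \ref{Basis} and \eqref{Cosets}, the Hecke algebra of $\rho_M$ in $\tilde M$ is therefore spanned by the $[w]$, for $w$ in the subgroup $W_M\subset W_\rho$ represented in $M$. The quotient $W_M/\Omega_0$ is a lattice of translations of $A$.

In particular the intertwining of $\rho_M$ is compact modulo the centre. An irreducible $E$ containing $\rho_M$ then has a nonzero matrix coefficient with compact support modulo the centre, so it is supercuspidal.

Suppose $E_1,E_2$ are irreducible and $eE_i^\rho\neq0$. The lattice $W_M/\Omega_0$ acts on the nonzero finite-dimensional space $\Hom_{\HH_0}(E_1^\rho,E_2^\rho)$, and has an eigenvector there. Every character of this lattice extends to an unramified character of $M$. So $E_2$ is an unramified twist of $E_1$. Conversely, such twists preserve the condition $eE^\rho\neq0$. Hence this condition defines one supercuspidal inertial class of $\tilde M$.

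By \eqref{Jacquet}, an irreducible $V$ has $eV^x\neq0$ exactly when its cuspidal support is conjugate into this class. The finitely generated projective representation which represents $V\mapsto eV^x$ is thus a generator of the corresponding block.
\end{proof}

\begin{lemma}\label{Contains}
If a genuine representation $V$ contains $\chi_h$ for some $h\in\mathcal B(G^0)$, then $V^y\neq0$ for some choice of $A$, $\sigma$ and generic $y\in A$.
\end{lemma}

\begin{proof}
By (a), $V$ contains $\kappa_h\otimes\tau$ for some irreducible genuine representation $\tau$ of $\tilde G^0_{h,0}/G^0_{h,0+}$. This $\tau$ is a quotient of the Harish-Chandra induction of a cuspidal $\sigma$. The inducing parabolic subgroup corresponds to a facet whose closure contains $h$. Take a generic $y$ in that facet, close to $h$. By (d), $\kappa_h\otimes\tau$ is a quotient of $\Ind_{\tilde K_y}^{\tilde K_h}\rho_y$.
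\end{proof}

\section{Exhaustion}\label{ExhaustionSection}

In this section $\alg G$ splits over a tame extension, and $p$ is odd and prime to the order of the absolute Weyl group. Fintzen \cite[Theorem 7.12]{Fin} proves that every irreducible representation of the linear group $G$ contains a type of Kim and Yu. In particular, it contains $\chi_h$ for some Yu datum and some $h$. We deduce the same for $\tilde G$.

\subsection{Test functions on the linear group}
Take $\epsilon=1$ in this subsection.

\begin{lemma}\label{Gradient}
Modulo commutators, $\HH$ is spanned by those $T_w$ for which some $h\in\overline C$ is the midpoint of $w^{-1}h$ and $wh$.
\end{lemma}

\begin{proof}
Call $w$ bad if $T_w$ is outside the span of these elements and the commutators. Suppose some coset of $\Wa$ contains a bad element, and consider its finitely many bad elements of least length. Among them choose $w$, and also $h\in\overline C$, so that $|wh-h|$ is minimal. Put
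$$\xi=(wh-h)+(w^{-1}h-h).$$
Subject to these choices, minimize the number $m$ of relevant walls through $h$ which strictly separate $h+\xi$ from $C$.

Suppose $m>0$. Then one of these walls is a wall of $C$. Let $s$ be its reflection, and let $\alpha$ be an affine function vanishing on it and positive on $C$. We have
$$\alpha(wh)+\alpha(w^{-1}h)=\alpha(h+\xi)<0.$$
Hence $\ell(sw)<\ell(w)$ or $\ell(ws)<\ell(w)$. Modulo commutators, $T_w$ is then a nonzero multiple of $T_{sw}T_s$ or of $T_sT_{ws}$, respectively.

If $\ell(sws)<\ell(w)$, this product is a combination of shorter basis elements in the same coset, which is impossible. So $sws$ is bad and has the same length as $w$. It moves $h$ by the same distance, and replaces $h+\xi$ by $s(h+\xi)$. This lowers $m$, a contradiction.

Thus $m=0$, and $h+t\xi\in\overline C$ for small $t>0$. But $-2\xi$ is the gradient of $v\mapsto|wv-v|^2$ at $h$. Minimality forces $\xi=0$, so $w$ is not bad.
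\end{proof}

\begin{proposition}\label{Span}
Modulo commutators, $C_c^\infty(G)$ is spanned by functions $\Phi$ of the following two kinds.
\begin{enumerate}
\item No element of the support of $\Phi$ lies in a compact subgroup.
\item For some Yu datum and some $h$, the support of $\Phi$ normalizes $K_h^+$, and $\Phi$ is fixed under left convolution by the idempotent of $\chi_h$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $\rho_y$, choose a primitive idempotent $e_y\in C^\infty(K_y)$ belonging to $\rho_y$. Then $V^y\cong e_yV$. Natural maps $V^y\to V^z$ become elements of $e_zC_c^\infty(G)e_y$, with the same supports.

By Fintzen's theorem and Lemma \ref{Contains}, no irreducible representation is killed by all the $e_x$, as the datum, $A$, $\sigma$ and $x$ vary. So these idempotents generate $C_c^\infty(G)$ as a two-sided ideal. Modulo commutators we have $\Phi_1e_x\Phi_2\equiv e_x\Phi_2\Phi_1e_x$. It therefore suffices to treat the elements $T_w$ of Lemma \ref{Gradient}.

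Take a generic $y\in C$ close to the point $h$ of that lemma. By \eqref{Natural}, conjugation by $\Theta^\natural_{y,x}$ carries $T_w$ to $\Phi=\Theta^\natural_{y,wy}[w]$. So $T_w\equiv\Phi$, and $\Phi$ is supported on $K_y\dot wK_y$. Put $v=wh-h$. If $v=0$, then $\Phi$ is of the second kind, by (d).

Suppose $v\neq0$, and choose $U$ with weights nonnegative on $v$. Every element of $K_y\dot wK_y$ is conjugate to some $g=\bar u\,k\,u\,\dot w$, with $\bar u\in K_y\cap\bar U$, $k\in K_M$ and $u\in K_y\cap U$. The elements $\bar u,k,u$ all fix $h$. Hence $k$ fixes $A$ pointwise, $u$ fixes $h+v$, and $\bar u$ fixes $h-v$. It follows that
$$g^{-1}h=h-v=\bar u(h-v),\qquad h=\bar uh,\qquad gh=\bar u(h+v).$$
So the segments $[g^ih,g^{i+1}h]$ form a local geodesic in $\mathcal B(G)$, hence a geodesic. The orbit of $h$ under $g$ is unbounded, and $\Phi$ is of the first kind.
\end{proof}

\subsection{Transfer to the cover}
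Now let $\epsilon$ be arbitrary.

\begin{thm}\label{Exhaustion}
Every irreducible genuine representation $(\pi,V)$ of $\tilde G$ contains $\chi_h$, for some Yu datum and some $h$.
\end{thm}

\begin{proof}
Let $\mathcal U\subset G$ be the union of the pro-$p$ subgroups. It is stable under conjugation. It is open and closed: in a faithful representation, it is defined by the condition that the characteristic polynomial be integral and reduce to a power of $X-1$.

Each $g\in\mathcal U$ has a unique lift $\hat g$ lying in a pro-$p$ subgroup of $\tilde G$. If $g$ normalizes a pro-$p$ group $K$, then $K$ and $g$ lie in one pro-$p$ group. Thus
\begin{equation}\label{Hat}
Kg\subset\mathcal U,\qquad\widehat{kg}=\hat k\,\hat g\quad(k\in K).
\end{equation}
In particular $g\mapsto\hat g$ is continuous. For $\Phi\in C_c^\infty(G)$, the operator
$$\pi_0(\Phi)=\int_{\mathcal U}\Phi(g)\,\pi(\hat g)\,dg$$
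has finite rank, by admissibility. Its trace is a conjugation-invariant distribution on the linear group $G$, and so vanishes on commutators in $C_c^\infty(G)$.

Suppose $V$ contains no $\chi_h$. If $\Phi$ is of the first kind in Proposition \ref{Span}, its support misses $\mathcal U$, so $\pi_0(\Phi)=0$. If it is of the second kind, then \eqref{Hat} shows that the image of $\pi_0(\Phi)$ is $\chi_h$-isotypic, so again $\pi_0(\Phi)=0$. The distribution is therefore zero.

But its value on the idempotent of an open pro-$p$ subgroup $K$ is $\dim V^K$. This is positive for small $K$, a contradiction.
\end{proof}

\section{The Shimura correspondence}\label{ShimuraSection}

\begin{proof}[Proof of Theorem B]
Some irreducible $V$ in $\mathfrak s$ contains some $\chi_h$. In depth zero this holds by definition, with the trivial datum. In the other case it is Theorem \ref{Exhaustion}. By Lemma \ref{Contains}, we can choose $A$, $\sigma$, $x$ and a primitive idempotent $e\in\HH_0$ with $eV^x\neq0$. Proposition \ref{Block} identifies $\mathfrak s$ with the category of $e\HH e$-modules.

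For (1), apply Section \ref{HeckeSection} also to $\tilde G^0$, with the trivial datum and the same $A$, $\sigma$ and $x$. Let $\HH^0$ be the resulting Hecke algebra. By Proposition \ref{YuFacts}(f), $N_A$ preserves $\kappa_M$. As $\kappa_M$ is irreducible on $J_x\cap M$, the group $W_\rho$ is the stabilizer of $\sigma$ in both constructions.

Using the extension of $\kappa_M$, we may take $t_w=\kappa_M(\dot w)\otimes t^0_w$, where $t^0_w$ is the intertwiner chosen for $\sigma$. The two cocycles $\mu$ then agree. By Lemma \ref{Wall}, so do the relevant walls, their reflections and their parameters. Proposition \ref{Presentation} gives an isomorphism $\HH\cong\HH^0$ which identifies the subalgebras spanned by $\Omega_0$. By Proposition \ref{Block}, the $e\HH^0e$-modules form a depth-zero block of $\tilde G^0$. This proves (1).

For (2) and (3), let $\alg H$ and $u$ be given by Proposition \ref{LinearGroup}, applied to $\alg G^0$, $A$ and $\sigma$. Then (3) holds by construction. Apply Section \ref{HeckeSection} to the linear group $H$, with the trivial datum and the representation $u$. Every wall of $A_H$ is relevant, so the chamber of relevant walls is a facet. Since $\alg H$ is simply-connected, the stabilizer of this facet is parahoric. The group $\Omega$ for $H$ is therefore trivial, and $\HH(H,u)$ is the Iwahori--Hecke algebra of the reflection group of $A_H$.

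By Proposition \ref{LinearGroup}, the relevant walls of $A$ are exactly the preimages of the walls of $A_H$, and the parameters agree. Hence $\HH(\Wa,q)\cong\HH(H,u)$. Now \eqref{Corner} gives (2), with $\Omega_{\mathfrak s}=\Omega_e$ and $\mu_{\mathfrak s}=\mu_e$.
\end{proof}

\end{document}
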